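\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fh}{\mathfrak{h}}
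\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rankin--Selberg integrals for exterior powers]{Whittaker supports and Rankin--Selberg integrals for exterior powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fourier coefficient, Whittaker support, Speh representation, exterior cube, Rankin--Selberg integral, dimension equation, preprojective algebra.}

\begin{abstract}
Let $K$ be a number field and let $\pi$ be a cuspidal representation of $\GL_n(\A_K)$. For $n=7$ and $n=8$ we construct a Rankin--Selberg integral for the exterior cube $L$-function of $\pi$. It pairs a Fourier coefficient of a Speh representation with the mirabolic Eisenstein series on $\GL_7$, respectively $\GL_{16}$. It represents the exterior cube $L$-function times explicit standard and exterior square $L$-functions.

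These integrals belong to a family indexed by Dynkin diagrams, which also gives the $L$-functions $\wedge^2\otimes\mathrm{std}$ of $\GL_5\times\GL_3$, $\GL_5\times\GL_4$ and $\GL_7\times\GL_2$. All five $L$-functions come from Eisenstein series on $E_7$ and $E_8$, while our integrals involve only general linear groups. As an application, a pole of the exterior cube $L$-function of $\GL_7$ at $s=1$ forces the non-vanishing of a period.

The main point is that the Whittaker supports of Speh representations impose the relations of a preprojective algebra on the terms of a Fourier expansion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A principal reason for attaching nilpotent orbits to automorphic representations is to find Eulerian integrals, see \cite{Gi06,FG}. The orbits predict, through Ginzburg's dimension equation, which integrals should unfold. Gomez, Gourevitch and Sahi \cite{GGS21} proved that an orbit in the Whittaker support of an automorphic representation carries a non-zero Fourier coefficient for \emph{every} compatible grading. In this paper we use their theorem, and their deformation of gradings, to construct new integrals.

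Let $K$ be a number field, $\A$ its ring of adeles and $\psi$ a non-trivial character of $K\backslash\A$. For a $K$-group $H$ write $[H]:=H(K)\backslash H(\A)$. All cuspidal representations and Hecke characters are unitary. For a cuspidal representation $\pi$ of $\GL_n(\A)$, let $\Delta(\pi,m)$ be the space of smooth vectors in the corresponding Speh representation of $\GL_{nm}(\A)$. If $nm=pw$, let $U$ be the standard unipotent radical of type $(w,\dots,w)$. For $\xi\in\Delta(\pi,m)$ and $g\in\GL_w(\A)$ set
\begin{equation}\label{=F}
F_\xi(g):=\int_{[U]}\xi\big(u\diag(g,\dots,g)\big)\,\psi\big(\tr(u_{1,2}+\dots+u_{p-1,p})\big)^{-1}du .
\end{equation}
This is the Fourier coefficient attached to the orbit $[p^w]$. Fix a Hecke character $\chi$. Let $E(g,\Phi,s)$ be the mirabolic Eisenstein series on $\GL_w(\A)$, twisted by $\chi^{-1}$, whose central character is inverse to that of $F_\xi$ (see \S\ref{subsec:Eis}).

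\begin{introthm}[\S\ref{subsec:PfCor}]\label{thm:cube}
Let $\pi$ be a cuspidal representation of $\GL_n(\A)$ with central character $\omega_\pi$. Let $\re s\gg0$, and let $S$ be a sufficiently large finite set of places.
\begin{enumerate}[(i)]
\item For $n=7$, $p=3$ and $\xi\in\Delta(\pi^\vee,3)$,
$$\int_{[\PGL_7]}F_\xi(g)E(g,\Phi,s)\,dg=Z_S(s)\,L^S(s,\pi,\wedge^3\otimes\chi)\prod_{k=0}^1L^S(2s-k,\pi,\wedge^6\otimes\chi^2).$$
\item For $n=8$, $p=3$ and $\xi\in\Delta(\pi^\vee,6)$, the analogous integral over $[\PGL_{16}]$, regularized by a Hecke operator, equals
$$Z_S(s)\,L^S(s,\pi,\wedge^3\otimes\chi)\prod_{k=0}^1L^S(2s-k,\pi,\wedge^6\otimes\chi^2)\prod_{k=0}^2L^S(3s-k,\pi\otimes\omega_\pi\chi^3).$$
\end{enumerate}
Here $\xi$ and $\Phi$ are pure tensors, and $Z_S$ is a product of local integrals that is non-zero for suitable $\xi$ and $\Phi$.
\end{introthm}

\subsection{The general case}\label{subsec:gen}
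Fix a non-empty finite collection of pairs of integers $(n_j,p_j)$ with $1\le p_j<n_j$. Let $\Gamma$ be the graph that consists of a chain $(j,1),\dots,(j,n_j-1)$ for each $j$, and of one more vertex $\beta$, joined to every $(j,p_j)$. We want to integrate a product of coefficients \eqref{=F}, one for each $j$, against $E$. The dimension equation for such an integral reduces to
\begin{equation}\label{=dim}
w\Big(2-\sum_j\frac{p_j(n_j-p_j)}{n_j}\Big)=2,\qquad n_jm_j=p_jw .
\end{equation}
The expression in parentheses is a Schur complement in the Cartan matrix of $\Gamma$. It is therefore positive if and only if $\Gamma$ is a Dynkin diagram. Up to replacing $p_j$ by $n_j-p_j$, the solutions of \eqref{=dim} in positive integers are the following. We write $\wedge^p n$ for the pair $(n,p)$.
\begin{center}
\begin{tabular}{c|l|l}
$\Gamma$ & pairs & $w$\\ \hline
$A_{2k-1}$ & $k\otimes k$ & $k$\\
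$D_{2k},\ D_{k+3},\ D_{k+2}$ & $\wedge^2(2k),\quad \wedge^24\otimes k,\quad 2\otimes2\otimes k$ & $k,\ 2k,\ 2k$\\
$E_6$ & $\wedge^36,\quad 2\otimes3\otimes3$ & $4,\ 12$\\
$E_7$ & $\wedge^37,\quad\wedge^26\otimes2,\quad\wedge^25\otimes3,\quad2\otimes3\otimes4$ & $7,\ 12,\ 15,\ 24$\\
$E_8$ & $\wedge^38,\quad\wedge^27\otimes2,\quad\wedge^25\otimes4,\quad2\otimes3\otimes5$ & $16,\ 28,\ 40,\ 60$
\end{tabular}
\end{center}

From now on we fix such a solution. Grade the simple Lie algebra of type $\Gamma$ by the coefficient of the simple root $\alpha_\beta$. The group $\prod_j\GL_{n_j}(\C)\times\C^\times$ acts on it by automorphisms, in such a way that the piece of degree one is $\bigotimes_j\wedge^{p_j}\otimes\mathrm{id}$. Let $r_i$ denote the representation on the piece of degree $i$. Let $\pi_j$ be a cuspidal representation of $\GL_{n_j}(\A)$, and put $\pi:=\boxtimes_j\pi_j$ and
$$\cL_v(s):=\prod_{i\ge1}\prod_{k=0}^{i-1}L(is-k,\pi_v\boxtimes\chi_v,r_i),\qquad \cL^S(s):=\prod_{v\notin S}\cL_v(s).$$
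For $\xi=\otimes\xi_j$ in $\Delta:=\boxtimes_j\Delta(\pi_j^\vee,m_j)$, put $F_\xi:=\prod_jF_{\xi_j}$.

\begin{introthm}[\S\S\ref{sec:unfold}--\ref{sec:ram}]\label{thm:main}
Let $v_0$ be a finite place at which $\pi,\chi,\xi$ and $\Phi$ are unramified.
\begin{enumerate}[(i)]
\item\label{it:conv} There is an element $\bT$ of the spherical Hecke algebra of $\GL_w(K_{v_0})$, whose adjoint acts on $E(\cdot,\Phi,s)$ by a non-zero Laurent polynomial $\hat\bT(s)$ in $q_{v_0}^s$, such that $|\bT F_\xi|$ is integrable against every function of moderate growth on $[\PGL_w]$. If the integers $w,m_1,m_2,\dots$ have no common factor, one can take $\bT=1$. Thus the following function is meromorphic on $\C$:
$$I(\xi,\Phi,s):=\hat\bT(s)^{-1}\int_{[\PGL_w]}\bT F_\xi(g)\,E(g,\Phi,s)\,dg .$$
\item\label{it:Euler} For pure tensors and $\re s\gg0$ we have $I(\xi,\Phi,s)=\prod_vZ_v(\xi_v,\Phi_v,s)$, where $Z_v$ is the local integral \eqref{=Zv}. In particular, $I$ does not depend on $v_0$ or $\bT$.
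\item\label{it:unr} For almost all $v$, the local integral of normalized unramified data equals $\cL_v(s)$.
\item\label{it:ram} For every $v$ and $s_0\in\C$, some finite sum of local integrals $Z_v(\xi_v,\Phi_v,s)$ extends holomorphically to a right half-plane containing $s_0$ and is non-zero at $s_0$.
\end{enumerate}
\end{introthm}

For $k\otimes k$ and $\wedge^2(2k)$ these are the integrals of Jacquet and Shalika \cite{JS81,JS90}. Different integrals were given for $\wedge^36$ in \cite{GR} and for $\wedge^26\otimes2$ in \cite{GH}. For the triple products and for $\wedge^24\otimes k$, the $L$-function of $r_1$ is a Rankin--Selberg convolution by \cite{Ra,KS,Kim}. We include these cases only because the proof is uniform. Our concern is with the remaining five:
$$\wedge^37,\qquad\wedge^38,\qquad\wedge^25\otimes3,\qquad\wedge^25\otimes4,\qquad\wedge^27\otimes2 .$$
We know of no earlier Rankin--Selberg integral for any of them. Their meromorphic continuation is known from Eisenstein series on $E_7$ and $E_8$ \cite{La,Sh}, and \eqref{=dim} shows that integrals of our shape do not lead outside the Langlands--Shahidi list. Integrals of Fourier coefficients that satisfy the dimension equation and involve a cusp form were studied in \cite{Gi15}. Speh representations are also a basic ingredient of \cite{CFGK19}.

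\subsection{Additional results}

\begin{introcor}[\S\ref{subsec:PfCor}]\label{cor:pole}
Let $\pi$ be a cuspidal representation of $\GL_7(\A)$ and let $S$ be sufficiently large. Then $L^S(s,\pi,\wedge^3\otimes\chi)$ is holomorphic for $\re s\ge1$, except for at most a simple pole at the point where $\omega_\pi^3\chi^7|\cdot|^{7(s-1)}$ is trivial. If it has a pole at $s=1$, then
$$\int_{[\PGL_7]}F_\xi(g)\,\chi(\det g)^{-1}dg\ne0\quad\text{for some }\xi\in\Delta(\pi^\vee,3).$$
\end{introcor}

This parallels the relation between the exterior square and the Shalika period in \cite{JS90}. Here the pole is expected to characterize twists of lifts from $G_2$.

\subsection{Open questions}
\begin{enumerate}
\item Does the non-vanishing of the period in Corollary \ref{cor:pole} imply the pole? This would follow from the holomorphy of all local integrals at $s=1$, which we do not prove.
\item Are the greatest common divisors of the ramified integrals the expected local factors?
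\item Is there an analogous integral when $\Gamma\setminus\{\beta\}$ has a component of type $D$ or $E$?
\end{enumerate}

\subsection{Structure of the paper}
In \S\ref{sec:prel} we recall what we need about Speh representations and preprojective algebras.

In \S\ref{sec:alg} we consider block companion matrices $\varphi_j$ of size $p_j$ with non-commuting entries $t_{j,r}$. We show that the relations $\sum_jt_{j,1}=0$ and $\varphi_j^{n_j}=0$ define an algebra $\cA$ of dimension exactly $w$.

In \S\ref{sec:unfold} we expand $F_\xi$ in degenerate Whittaker coefficients. The relevant terms are indexed by graded actions of the $t_{j,r}$ on $K^w$ with a given cyclic vector. The integration imposes the first relation, and the Whittaker supports impose the others. Hence only the regular representation of $\cA$ survives, and its coefficient is Eulerian.

In \S\ref{sec:unr} we show that the unramified integral counts graded lattices in a projective module over the preprojective algebra, and we count them by reflections. In \S\ref{sec:ram} we treat the remaining places.

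\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
Let $V:=K^w$ and $G:=\GL(V)$. Let $e\in V$ be the first basis vector and $P\subset G$ its stabilizer. Put
$$W_j:=V\otimes K^{p_j}=\bigoplus_{a=0}^{p_j-1}V\eps_a,\qquad H:=\prod_j\GL(W_j),\qquad\fh:=\operatorname{Lie}H,$$
and embed $G$ in $H$ diagonally. When a construction is performed for each $j$ separately, we omit the index $j$. Define $f\in\fh$ by $f(v\eps_a):=v\eps_{a+1}$, where $\eps_p:=0$. Let $U\subset H$ consist of all $x$ such that $x-1$ maps each $V\eps_a$ into $\bigoplus_{a'<a}V\eps_{a'}$.

A grading $V=\bigoplus_{d\ge0}V^d$ induces a grading of $W$, in which $V^d\eps_a$ has degree $d+a$, and hence a grading $\fh=\bigoplus\fh_d$. We attach to it the groups
$$N:=1+\fh_{<0},\qquad N_V:=N\cap G,\qquad M:=\prod_d\GL(V^d),\qquad X:=U\cap(1+\fh_{\ge0}).$$
Note that $U=(U\cap N)X$. An element $\varphi\in\fh_1$ defines a character $\psi_\varphi(n):=\psi(\tr\varphi n)$ of $N(\A)$, and a coefficient
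$$\cW_\varphi(\xi)(h):=\int_{[N]}\xi(nh)\psi_\varphi(n)^{-1}dn .$$
In the language of \cite{GGS21}, this is the Fourier coefficient of the Whittaker pair $(-2\deg,\varphi)$. For the trivial grading of $V$ we have $N=U$ and $F_\xi=\cW_f(\xi)|_{G(\A)}$. Adelic unipotent groups carry their Tamagawa measures.

\subsection{Speh representations}
We denote the partition $(n,\dots,n)$ of $nm$ by $[n^m]$.

\begin{thm}\label{thm:Speh}
Let $\varphi=(\varphi_j)\in\fh_1(K)$.
\begin{enumerate}[(i)]
\item\label{it:van} If $\varphi_j^{n_j}\ne0$ for some $j$, then $\cW_\varphi$ vanishes on $\Delta$.
\item\label{it:uniq} If each $\varphi_j$ has Jordan type $[n_j^{m_j}]$, then $\cW_\varphi$ does not vanish on $\Delta$. Moreover, for every $v$ the space of continuous $(N(K_v),\psi_\varphi)$-equivariant functionals on $\Delta_v$ is one-dimensional.
\item\label{it:const} The constant term of $\Delta(\pi_j^\vee,m_j)$ along the stabilizer of a subspace of $W_j$ vanishes unless $n_j$ divides the dimension of the subspace.
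\item\label{it:ind} If $\pi_{j,v}^\vee$ is induced from unramified characters $\chi_1,\dots,\chi_{n_j}$, then $\Delta(\pi_j^\vee,m_j)_v$ is the full normalized induction of the characters $\chi_a\circ\det$ of $\GL_{m_j}(K_v)$. This induction is irreducible.
\end{enumerate}
\end{thm}

For the neutral grading, the local vanishing and uniqueness are \cite[Theorem 4]{CFGK}. They pass to all gradings by \cite[Theorem A]{GGS17}, which says that a degenerate Whittaker model is a quotient of the neutral one. By \cite{JL}, the Whittaker support of $\Delta(\pi_j^\vee,m_j)$ is the orbit $[n_j^{m_j}]$. The non-vanishing for our grading then follows from \cite[Theorem 8.2.1(i)]{GGS21}. For \eqref{it:const} and \eqref{it:ind} see \cite{MW} and \cite[\S2.2]{CFGK}.

\subsection{The mirabolic Eisenstein series}\label{subsec:Eis}
Let $\omega$ be the central character of $F_\xi$, and put $\nu_s(g):=\chi(\det g)^{-1}|\det g|^{-s}$. For a Schwartz function $\Phi$ on $V(\A)$ and $\re s>1$ define
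$$E(g,\Phi,s):=\int_{K^\times\backslash\A^\times}\sum_{0\ne v\in V}\Phi\big((ag)^{-1}v\big)\,\nu_s(ag)\,\omega(a)\,d^\times a .$$
By \cite[\S4]{JS81}, this continues to a meromorphic family of functions of moderate growth. Its poles are simple, and can occur only where $\omega^{-1}\chi^w|\cdot|^{ws}$ or $\omega^{-1}\chi^w|\cdot|^{w(s-1)}$ is trivial. The residue at $s=1$ is a multiple of $\chi(\det g)^{-1}$.

\subsection{Preprojective algebras}
Let $\Pi$ be the preprojective algebra of $\Gamma$ over $K$. A $\Pi$-module consists of a vector space at each vertex and of two opposite maps along each edge, such that at each vertex a signed sum of the loops of length two vanishes. As $\Gamma$ is a tree, the choice of signs does not matter. Let $\cM:=\Pi e_\beta$ be the module of paths starting at $\beta$. Let $\cM_{i,l}$ be the span of the paths of length $l$ that end at $i$, and put $Y_{i,l}:=\bigoplus_{i'\sim i}\cM_{i',l}$. Let $h$ be the Coxeter number.

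\begin{thm}[{\cite[\S1.3 and \S2.3]{MOV}}]
The algebra $\Pi$ is finite-dimensional, with matrix Hilbert series $(1+\varsigma u^h)(1-Cu+u^2)^{-1}$. Here $C$ is the adjacency matrix of $\Gamma$, and $\varsigma$ is the non-trivial diagram automorphism in types $A$, $D_{2k+1}$, $E_6$ and the identity otherwise.
\end{thm}

In all the cases of our table, $\varsigma$ fixes $\beta$. Thus
\begin{equation}\label{=Hilb}
\dim\cM_{i,l}-\dim Y_{i,l-1}+\dim\cM_{i,l-2}=\delta_{i\beta}(\delta_{l,0}+\delta_{l,h}).
\end{equation}
The sequence
\begin{equation}\label{=mesh}
0\to\cM_{i,l-2}\to Y_{i,l-1}\to\cM_{i,l}\to0\qquad(1\le l\le h-1)
\end{equation}
is right exact by the definition of $\Pi$, and hence exact by \eqref{=Hilb}. It follows that the socle of $\cM$ is its top degree part, which is the line $\cM_{\beta,h-2}$. Summing \eqref{=Hilb} over $l$ gives $\sum_i(\dim\cM_i)\alpha_i=2\omega_\beta$, where $\omega_\beta$ is the fundamental weight. By \eqref{=dim}, this implies
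\begin{equation}\label{=dims}
\dim\cM_\beta=w,\qquad\dim\cM_{(j,n_j-1)}=m_j .
\end{equation}

\section{Some lemmas on companion matrices}\label{sec:alg}

\subsection{Companion matrices}
Let $t=(t_{j,r})_{1\le r\le p_j}$ be a tuple of endomorphisms of $V$. For each $j$ define $b:V\to W$, $c:W\to V$ and $\varphi_t$ by
$$b(v):=\sum_{r=1}^pt_r(v)\eps_{p-r},\qquad c\Big(\sum_av_a\eps_a\Big):=v_{p-1},\qquad\varphi_t:=f+bc .$$
Then $\varphi_t^a(v\eps_0)=v\eps_a$ for $a<p$, and $\varphi_t^p(v\eps_0)=b(v)$. If $V$ is graded, we call $t$ \emph{homogeneous} if each $t_{j,r}$ has degree $r$. In this case $\varphi_t\in\fh_1$.

For $\zeta\in\fh$ define $y(\zeta)\in\fh$ by $y(\zeta)(v\eps_a):=\zeta^a(v\eps_0)$. Since $U$ fixes $V\eps_0$ pointwise,
\begin{equation}\label{=y}
y(x\zeta x^{-1})=x\,y(\zeta)\ \text{ for }x\in U,\qquad y(g\zeta g^{-1})=g\,y(\zeta)g^{-1}\ \text{ for }g\in G .
\end{equation}

\begin{lemma}\label{lem:poly}
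Fix a grading and a homogeneous basis of $V$. Let $x\in X$, let $t$ be homogeneous, and let $\zeta\in x^{-1}(\varphi_t+\fh_{\le0})x$. Then the entries of $x$ and of $t$ are given by universal polynomials with integer coefficients in the entries of $\zeta$.
\end{lemma}
\begin{proof}
Put $\zeta':=x\zeta x^{-1}$. Then $y(\zeta')\in N$ and $y(\zeta)=x^{-1}y(\zeta')$. Order the basis vectors $v\eps_a$ by increasing degree, and those of equal degree by decreasing $a$. Then $X$ is lower unitriangular and $N$ is upper unitriangular. By Gauss elimination, the entries of $x^{-1}$ are minors of $y(\zeta)$. Finally, $\varphi_t$ is the part of degree one of $x\zeta x^{-1}$.
\end{proof}

\subsection{The algebra $\cA$}

\begin{defn}
Let $\cA$ be the graded $K$-algebra with generators $t_{j,r}$ of degree $r$ and relations
$$\sum_jt_{j,1}=0,\qquad\varphi_{t,j}^{\,n_j}=0\ \text{ for all }j .$$
Here $\varphi_{t,j}$ is viewed as a $p_j\times p_j$ matrix over the free algebra.
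\end{defn}

To an $\cA$-module $V$ we attach a $\Pi$-module $\cM(V)$. Write $\varphi=\varphi_t$. Place $V$ at $\beta$, and at the vertex $(j,a)$ place
$$\cM(V)_a:=\varphi^aW\ \ (a\ge p),\qquad\cM(V)_a:=f^{p-a}\varphi^pW\ \ (a\le p).$$
Note that $f=\varphi-bc$ preserves $\varphi^pW$. The maps between $\beta$ and $(j,p)$ are $b$ and $c$. Along the chain, the maps towards $p$ are the inclusions. The maps away from $p$ are $\varphi$ on the side $a\ge p$ and $f$ on the side $a\le p$. The preprojective relations follow from $\varphi-f=bc$, $\varphi^n=f^p=0$ and $\sum_jc_jb_j=\sum_jt_{j,1}=0$. This is a form of the correspondence between nilpotent slices and quiver varieties of type $A$ \cite{Ma,MV}. When all $p_j=1$, the description of $\cA$ given by the next proposition is in \cite[\S3.1]{MOV}.

\begin{prop}\label{prop:A}
We have $\cM(\cA)\cong\cM$. In particular $\dim\cA=w$, and in the regular representation of $\cA$ each $\varphi_j$ has Jordan type $[n_j^{m_j}]$.
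\end{prop}
\begin{proof}
Since $\varphi^pW=\sum_a\varphi^ab(V)$, the module $\cM(\cA)$ is generated by $1\in\cA$. This gives an epimorphism $\cM\to\cM(\cA)$, and so $\dim\cA\le w$.

Next we make $\cM_\beta$ into a cyclic $\cA$-module. In $\cM$, let $b$ and $c$ be the maps between $\beta$ and $(j,p)$, and let $\lambda_\pm$ be the loops at $(j,p)$ through $(j,p\pm1)$. The relations of $\Pi$ give $\lambda_+=\lambda_-+bc$ and $\lambda_-^p=\lambda_+^{n-p}=0$. They also show that any loop at $(j,p)$ within the chain is a word in $\lambda_\pm$. Hence the operators $t_r:=c\lambda_-^{r-1}b$ generate $\cM_\beta$ from $e_\beta$. They satisfy $\sum_jt_{j,1}=0$. Define
$$\theta:\cM_{(j,p)}\to\cM_\beta\otimes K^p,\qquad\theta(z):=\sum_{r=1}^p(c\lambda_-^{r-1}z)\,\eps_{p-r}.$$
Then $\theta\lambda_-=f\theta$ and $\theta(bv)=\varphi_t^p(v\eps_0)$, and thus $\theta\lambda_+=\varphi_t\theta$. So the image of $\theta$ contains the image of $\varphi_t^p$ and is killed by $\varphi_t^{n-p}$. This proves $\varphi_t^n=0$.

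Therefore $\dim\cA=w$, and the kernel of $\cM\to\cM(\cA)$ vanishes at $\beta$. Thus the kernel does not meet the socle, and so it is zero. The Jordan type follows from \eqref{=dims}.
\end{proof}

The maps in $\cM(\cA)$ are homogeneous, and each loop of length two has degree one. Hence at each vertex the decomposition by degree agrees with the decomposition by path length.

\begin{example}
For $\wedge^2(2k)$ we have $t_1=0$ and $\cA=K[t_2]/(t_2^k)$. For $\wedge^37$ the algebra $\cA$ is generated by $t_2$ and $t_3$, and has one basis vector in each of the degrees $0,2,3,4,5,6,8$.
\end{example}

\section{Proof of Theorem \ref{thm:main}(\ref{it:conv}) and (\ref{it:Euler})}\label{sec:unfold}

\subsection{An estimate}
Fix a grading of $V$, and let $\|\cdot\|$ denote a height on $H(\A)$.

\begin{lemma}\label{lem:est}
There is $r$ with the following property. For every $\xi\in\Delta$ there is a compact set $\Omega$ such that for every $B$, every rational homogeneous $t$, and all $x\in X(\A)$ and $m\in M(\A)$,
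$$|\cW_{\varphi_t}(\xi)(xm)|\ll_{\xi,B}\|m\|^r\,1_\Omega(x'_{\rm fin},t'_{\rm fin})\,\big(1+|x'_\infty|+|t'_\infty|\big)^{-B},$$
where $x':=m^{-1}xm$ and $t':=m^{-1}tm$. The bound is uniform over the translates of $\xi$ by a compact subset of $H(\A)$.
\end{lemma}
\begin{proof}
Put $g:=xm=mx'$, and suppose that the left-hand side is not zero. The function $h\mapsto\cW_{\varphi_t}(\xi)(gh)$ transforms on the left by a character of $g^{-1}N(\A)g$. The elements of $\fh(\A)$ that define this character form the affine space
$$g^{-1}(\varphi_t+\fh_{\le0})g=x'^{-1}(\varphi_{t'}+\fh_{\le0})x' .$$
We choose a point $\zeta$ in it. The character is trivial on the elements of a congruence subgroup that fixes $\xi$. By duality, we can choose $\zeta_{\rm fin}$ in a compact set that depends only on $\xi$. Let $\zeta_\infty$ be of minimal length. Then the derivative of the character along some unit vector $Y$ in the Lie algebra of $g^{-1}N(K_\infty)g$ has size $\gg|\zeta_\infty|$. We differentiate $B$ times along $Y$ and use the uniform moderate growth of $\xi$. This gives
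$$|\cW_{\varphi_t}(\xi)(g)|\ll_B\|g\|^r(1+|\zeta_\infty|)^{-B}.$$
Now $\|g\|\ll\|m\|\,\|x'\|$, and $x'$ and $t'$ are polynomial in $\zeta$ by Lemma \ref{lem:poly}.
\end{proof}

\subsection{The Fourier expansion}\label{subsec:exp}

\begin{defn}
A \emph{datum of length $k$} consists of a grading $V=V^0\oplus\dots\oplus V^k$ with $e\in V^0$ and of a rational homogeneous tuple $t$. We require that the subspace $V'$ generated by $e$ under the $t_{j,r}$ contain $V^d$ for all $d<k$. Some of the $V^d$ may be zero. We identify two data if they define the same increasing filtration and the same operators on the associated graded space. A datum is \emph{complete} if $V'=V$.

The \emph{truncation} of a datum of length $k+1$ is obtained by discarding the components of $t$ with values in $V^{k+1}$ and then merging $V^{k+1}$ with $V^k$.
\end{defn}

For a datum $\sigma$ and $g\in G(\A)$ put
$$T_\sigma(\xi)(g):=\int_{X(\A)}\cW_{\varphi_t}(\xi)(xg)\,dx=\int_{(U\cap N)(\A)\backslash U(\A)}\cW_{\varphi_t}(\xi)(ug)\psi_f(u)^{-1}du .$$
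The integrals converge by Lemma \ref{lem:est}. They agree because $\psi_f$ equals $\psi_{\varphi_t}$ on $U\cap N$ and is trivial on $X$. The second expression shows that $T_\sigma$ depends only on $\sigma$, and that
\begin{equation}\label{=equiv}
T_\sigma(\xi)(\gamma g)=T_{\gamma^{-1}\sigma}(\xi)(g),\qquad T_\sigma(\xi)(ng)=\psi\Big(\sum_j\tr t_{j,1}n\Big)T_\sigma(\xi)(g)
\end{equation}
for $\gamma\in P(K)$ and $n\in N_V(\A)$. There is one datum of length $0$, and for it $T_\sigma(\xi)=F_\xi$.

The next lemma is a root exchange in the sense of \cite{GRS}, along a deformation of the grading as in \cite{GGS17,GGS21}.

\begin{lemma}\label{lem:step}
For every datum $\sigma$ we have $T_\sigma(\xi)=\sum_{\sigma'}T_{\sigma'}(\xi)$, where $\sigma'$ runs over the data with truncation $\sigma$. The sum converges absolutely.
\end{lemma}
\begin{proof}
Let $k$ be the length of $\sigma$ and put $\varphi:=\varphi_t$. Choose $R\subset V^k$ with $V=V'\oplus R$. Put $A:=V'\otimes K^p$ and $B:=R\otimes K^p$. Both are preserved by $\varphi$. Define a new grading by moving $R$ to degree $k+1$, and mark by a prime the objects $N',X',\cW'$ attached to it. In terms of the old grading, put
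$$\fx:=\Hom(A,B)_{-1},\qquad\fy:=\Hom(B,A)_0,\qquad C:=N\cap N' .$$
Then $N=C\rtimes(1+\fx)$ and $N'=C\rtimes(1+\fy)$, and the dual space of $\fy$ is $\Hom(A,B)_0$. We expand the $(C,\psi_\varphi)$-coefficient of $\xi$ along $[\fy]$ and integrate over $[\fx]$. This gives
\begin{equation}\label{=four}
\cW_\varphi(\xi)(h)=\int_{[\fx]}\ \sum_{\eta\in\Hom(A,B)_0}\cW'_{\varphi+\eta}(\xi)\big((1+x)h\big)\,dx ,
\end{equation}
with absolute convergence. For rational $x$ we have
$$\cW'_{\varphi+\eta}(\xi)((1+x)h)=\cW'_{\varphi+\eta+[\varphi,x]}(\xi)(h).$$

Call $\eta$ \emph{reduced} if it vanishes on $V'\eps_a$ for all $a<p-1$. For each $\eta$ there is a unique $x\in\fx$ such that $\eta+[\varphi,x]$ is reduced. Indeed, $x$ vanishes on $V'\eps_0$ for reasons of degree, and the condition is the recursion $x(v\eps_{a+1})=\eta(v\eps_a)+\varphi x(v\eps_a)$. Hence \eqref{=four} unfolds to
$$\cW_\varphi(\xi)(h)=\sum_{\eta\text{ reduced}}\ \int_{\fx(\A)}\cW'_{\varphi+\eta}(\xi)\big((1+x)h\big)\,dx .$$
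A reduced $\eta$ is a collection of maps $\tau_{j,r}:V'\cap V^{k+1-r}\to R$, and $\varphi+\eta=\varphi_{t+\tau}$. Thus the reduced $\eta$ correspond bijectively to the data $\sigma'$. Finally, $1+\fx\subset U$, and multiplication is a measure-preserving bijection $(1+\fx)\times X\to X'$. It remains to integrate over $X(\A)$, which is justified by Lemma \ref{lem:est}.
\end{proof}

Put $\bar p:=\max p_j$ and $k_0:=w\bar p$. By Lemma \ref{lem:step}, $F_\xi$ is an iterated sum of the $T_\sigma(\xi)$ over the data of length $k_0$. Until the end of this section all data have length $k_0$.

\begin{lemma}\label{lem:Hecke}
There is a spherical Hecke operator $\bT$ at $v_0$ with $\hat\bT\ne0$, such that $T_\sigma(\bT\xi)=0$ for all incomplete $\sigma$. If $w,m_1,m_2,\dots$ have no common factor, one can take $\bT=1$.
\end{lemma}
\begin{proof}
Let $\sigma$ be incomplete and put $a:=\dim V'$, so that $0<a<w$. Consecutive degrees that occur in $V'$ differ by at most $\bar p$. Hence $V=V'\oplus V^{k_0}$, and all degrees of $A:=V'\otimes K^p$ are less than $k_0$. Thus $N$ contains the unipotent radical of the stabilizer of $A$ in $H$, and $\cW_{\varphi_t}$ factors through the corresponding constant term. By Theorem \ref{thm:Speh}\eqref{it:const}, it vanishes unless all the numbers $ap_j/n_j=am_j/w$ are integers. This proves the second assertion.

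In general, let $z\in G(K_{v_0})$ act by a uniformizer on $V'$ and by $1$ on $V^{k_0}$. It is central in the Levi subgroup of the stabilizer of $A$, and it normalizes $X$. The Jacquet modules of $\Delta_{v_0}$ have finite length, and there are finitely many gradings of length $k_0$ up to conjugacy. Hence there is a non-zero polynomial $Q$, independent of $\sigma$, such that $Q(z)$ kills $T_\sigma(\xi)$. Here $z$ acts by left translation.

By \eqref{=equiv}, $T_\sigma(\xi)$ is left invariant under the unipotent radical of the stabilizer of $V'$ in $G$. So the spherical Hecke algebra $\C[x_1^{\pm1},\dots,x_w^{\pm1}]^{S_w}$ acts on it through the Hecke algebra of the Levi subgroup. In the latter, $z$ equals $c_ax_1\cdots x_a$ for a constant $c_a\ne0$. Therefore
$$\bT:=\prod_{0<a<w}\ \prod_{I\subset\{1,\dots,w\},\,|I|=a}Q\Big(c_a\prod_{i\in I}x_i\Big)$$
kills every incomplete $T_\sigma(\xi)$. The number $\hat\bT(s)$ is the value of $\bT$ at a point with $w-1$ coordinates proportional to $q_{v_0}^{\pm s}$ and one coordinate proportional to $q_{v_0}^{\mp(w-1)s}$. No product $\prod_{i\in I}x_i$ above is then constant in $s$. Hence $\hat\bT\ne0$.
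\end{proof}

The use of a Hecke operator for regularization is borrowed from the theory of the Siegel--Weil formula, see \cite{Ich}.

\begin{lemma}\label{lem:conv}
For all sufficiently large real $s$, and all $\xi$ and $\Phi$,
$$\int_{P(K)\backslash G(\A)}\ \sum_{\sigma\text{ complete}}\ \int_{X(\A)}|\cW_{\varphi_t}(\xi)(xg)|\,dx\ |\Phi(g^{-1}e)|\,|\det g|^{-s}dg<\infty .$$
\end{lemma}
\begin{proof}
The filtrations fall into finitely many $P(K)$-orbits, so we may unfold and fix a grading. By the Iwasawa decomposition and Lemma \ref{lem:est}, it is enough to bound
$$\int_{[M]}\|m\|^{r'}|\det m|^{-s}\sum_{(v,t)}\Psi_B(m^{-1}v,m^{-1}tm)\,dm .$$
Here $(v,t)$ runs over the rational pairs such that $v\in V^0$ generates $V$. The function $\Psi_B$ has compact support at the finite places and decays to order $B$ at infinity. The exponent $r'$ does not depend on $B$.

By reduction theory we may assume that $m$ is a positive real diagonal matrix $a=\diag(a_i)$ times an element of a fixed compact set. Then $(v,t)$ lies in a fixed lattice. The words of length less than $w$ in the $t_{j,r}$, applied to $v$, span $V$. So for each $i$ one of these vectors has a non-zero $i$-th coordinate, and this coordinate lies in a fixed fractional ideal. Hence
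$$(1+|a^{-1}v|+|a^{-1}ta|)^w\gg a_i^{-1}\quad\text{for all }i .$$
We use a fixed part of the decay of $\Psi_B$ to sum over the lattice, and apply this inequality to the rest. For every $B$, the integral is then bounded by a multiple of
$$\prod_i\int_0^\infty\max(a_i,a_i^{-1})^{r''}\,a_i^{-[K:\mathbb{Q}]s}\,\min(1,a_i)^B\,d^\times a_i ,$$
where $r''$ is independent of $s$ and $B$. This is finite if $s>r''$ and $B$ is large in terms of $s$.
\end{proof}

\subsection{The unfolding}
By the last three lemmas, $\bT F_\xi=\sum_{\sigma\text{ complete}}T_\sigma(\bT\xi)$ almost everywhere. Moreover, for all large real $s$, the function $|\bT F_\xi|$ is integrable over $[\PGL_w]$ against the Eisenstein series formed from trivial characters and the standard $\Phi\ge0$. On a Siegel set, a single term of that series is already $\gg(a_1/a_w)^s$. This proves Theorem \ref{thm:main}\eqref{it:conv}.

For $\re s\gg0$ we unfold $E$ and obtain
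$$\int_{[\PGL_w]}\bT F_\xi\cdot E=\int_{P(K)\backslash G(\A)}\ \sum_{\sigma\text{ complete}}T_\sigma(\bT\xi)(g)\,\Phi(g^{-1}e)\,\nu_s(g)\,dg .$$
By Lemma \ref{lem:conv} we may unfold the sum over the filtrations of each type, and then integrate over $[N_V]$. By \eqref{=equiv}, only the data with $\sum_jt_{j,1}=0$ survive. By Theorem \ref{thm:Speh}\eqref{it:van}, only those with $\varphi_{t,j}^{n_j}=0$ contribute. For such a datum, $V$ is a graded $\cA$-module generated by $e$. Since $\dim\cA=w$, there is a unique graded isomorphism $\cA\to V$ that sends $1$ to $e$. So the surviving data form one $P(K)$-orbit, with stabilizer $N_V(K)$.

From now on we identify $V$ with $\cA$ by means of a basis of monomials, with $e=1$. We let $\sigma$ and $\varphi=\varphi_t$ refer to the regular representation. Moving $\bT$ to the other factor of the integrand cancels $\hat\bT(s)^{-1}$, and we get
$$I(\xi,\Phi,s)=\int_{N_V(\A)\backslash G(\A)}\int_{X(\A)}\cW_\varphi(\xi)(xg)\,\Phi(g^{-1}e)\,\nu_s(g)\,dx\,dg .$$
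By Proposition \ref{prop:A} and Theorem \ref{thm:Speh}\eqref{it:uniq}, the functional $\xi\mapsto\cW_\varphi(\xi)(1)$ is a product of non-zero local functionals $\cW_v$. This proves Theorem \ref{thm:main}\eqref{it:Euler}, with
\begin{equation}\label{=Zv}
Z_v(\xi_v,\Phi_v,s):=\int_{N_V(K_v)\backslash G(K_v)}\int_{X(K_v)}\cW_v(xg\,\xi_v)\,\Phi_v(g^{-1}e)\,\nu_s(g)\,dx\,dg .
\end{equation}
\hfill$\Box$

\section{Proof of Theorem \ref{thm:main}(\ref{it:unr})}\label{sec:unr}

In this section all spaces are taken over $K_v$. Let $\cO$ be the ring of integers, $\varpi$ a uniformizer and $q$ the order of the residue field. We assume that $\pi$, $\chi$ and $\psi$ are unramified at $v$. Our \emph{reference lattices} are $\cO^w\subset V$, the lattices $\varphi^a(\cO^w\otimes\cO^p)\subset\varphi^aW$, and the $\cO$-spans of the paths in $\cM_{i,l}$. Excluding finitely many $v$, we assume that the span of the paths in $\cM_\beta=V$ is $\cO^w$, that the lattices $\varphi^a(\cO^w\otimes\cO^p)$ are saturated in $\cO^w\otimes\cO^p$, and that \eqref{=mesh} is exact on the reference lattices.

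For a lattice $\Lambda$ in any of these spaces, or in a graded piece of one, put $[\Lambda]:=\log_q\vol(\Lambda)$, where the reference lattice has volume one. Groups of integral points also have volume one. Let $\lambda_{j,1},\dots,\lambda_{j,n_j}$ be the Satake parameters of $\pi_{j,v}$, and put
$$z_{(j,a)}:=\lambda_{j,a+1}/\lambda_{j,a},\qquad z_\beta:=\chi_v(\varpi)q^{-s}\prod_j\lambda_{j,1}\cdots\lambda_{j,p_j}.$$
For a root $\gamma=\sum\gamma_i\alpha_i$ put $z^\gamma:=\prod z_i^{\gamma_i}$. By the definition of the representations $r_i$,
\begin{equation}\label{=Lroots}
\cL_v(s)=\prod_{\gamma>0}\ \prod_{k=0}^{\gamma_\beta-1}(1-q^kz^\gamma)^{-1}.
\end{equation}

\subsection{The spherical function}
Fix $j$, and put $W_a:=\varphi^aW$. We view the normalized spherical function $\cW$ in the $(N,\psi_\varphi)$-model of $\Delta(\pi_j^\vee,m)_v$ as a function on lattices in $W$. For $m=1$ the following is Shintani's formula \cite{Shi}.

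\begin{prop}\label{prop:sph}
For a graded lattice $\Lambda_0\subset W$ we have
\begin{equation}\label{=sph}
\cW(\Lambda_0)=\big(\lambda_1q^{m(n-1)/2}\big)^{[\Lambda_0]}\ q^{-\sum_d[\Lambda_0^d]\dim W_1^{\le d}}\ \sum\ \prod_{a=1}^{n-1}z_a^{[\Lambda_a]} .
\end{equation}
The sum is over all graded lattices $\Lambda_a\subset W_a$, $1\le a<n$, with $\varphi\Lambda_{a-1}\subset\Lambda_a\subset\Lambda_{a-1}$.
\end{prop}
\begin{proof}
Put $H^\flat:=\prod_{a=1}^{n-1}\GL(W_a)$, and let $N^\flat\subset H^\flat$ consist of the elements $1+(\text{negative degree})$. Let $\mathfrak A$ be the affine space of tuples $\alpha=(\alpha_a)$ with $\alpha_a\in\varphi+\Hom(W_{a-1},W_a)_{\le0}$. All these maps are onto, so $N^\flat$ acts freely on $\mathfrak A$. View $\alpha_a$ as an endomorphism of $W_{a-1}$ and put $\Psi(\alpha):=\psi(\sum_a\tr\alpha_a)$. A telescoping sum shows that $\Psi$ is $N^\flat$-invariant, and that replacing $\alpha_1$ by $\alpha_1n_0$ with $n_0\in N$ multiplies $\Psi$ by $\psi_\varphi(n_0)$. For $y\in(\C^\times)^n$ and any lattice $\Lambda_0$, define
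$$\cW_y(\Lambda_0):=\int_{N^\flat\backslash H^\flat}\int_{\mathfrak A}1\big[\alpha_a\Lambda_{a-1}\subset\Lambda_a\text{ for all }a\big]\prod_{a=0}^{n-1}y_a^{[\Lambda_a]}\ \Psi(\alpha)^{-1}\,d\alpha\,dh ,$$
where $\Lambda_a$, for $a\ge1$, is the translate of the reference lattice by $h_a$. This function is $(N,\psi_\varphi)$-equivariant.

Let $\Lambda_0$ be graded. By the Iwasawa decomposition, the outer integral is a sum over graded lattices, weighted by the inverse volumes of their stabilizers in $N^\flat$. The inner integral vanishes unless $\varphi\Lambda_{a-1}\subset\Lambda_a\subset\Lambda_{a-1}$ for all $a$. In that case it contributes the volume of $\bigoplus_a\Hom(\Lambda_{a-1},\Lambda_a)_{\le0}$. In the logarithm of the ratio of the two volumes, $[\Lambda_0^d]$ has coefficient $-\dim W_1^{\le d}$. For $a\ge1$, the coefficient of $[\Lambda_a^d]$ is
$$\big(\dim W_{a-1}^{\ge d}-\dim W_a^{>d}\big)+\big(\dim W_a^{<d}-\dim W_{a+1}^{\le d}\big)=\dim(\ker\varphi)^{\ge d}+\dim(\ker\varphi)^{<d}=m .$$
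Here we used that $\ker\varphi=W_{n-1}$. The same computation without $\Psi$ shows absolute convergence for small $y_1,\dots,y_{n-1}$. Thus each value of $\cW_y$ is a Laurent polynomial in $y$. It equals the right-hand side of \eqref{=sph} at the point $y^*$ given by
$$y_0^*:=\lambda_1q^{m(n-1)/2},\qquad y_a^*:=q^{-m}z_a\quad(a\ge1).$$

Now put $\phi_y(\Lambda_0):=\prod_{a=0}^{n-1}y_a^{[\varphi^a\Lambda_0]}$. This is the spherical vector of a representation $I(y)$, induced from a character of the stabilizer of the flag $(\ker\varphi^a)_a$. Since $y_0^*\cdots y_{a-1}^*=\lambda_aq^{m(n+1-2a)/2}$, Theorem \ref{thm:Speh}\eqref{it:ind} identifies $I(y^*)$ with the local Speh representation. For small $y$, integrate first over $H^\flat$ and then over $N^\flat\backslash\mathfrak A$. The group $\GL(W)\times H^\flat$ acts transitively on the pairs formed by a lattice $\Lambda_0$ and a chain of epimorphisms $\alpha$. So the integral over $H^\flat$ is a constant times $\Psi(\alpha)^{-1}\prod_ay_a^{[\alpha_a\cdots\alpha_1\Lambda_0]}$. Hence $\cW_y$ is an integral of left translates of $\phi_y$. Consequently, every linear relation between right translates of $\phi_y$ holds for $\cW_y$.

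This persists at $y^*$. Indeed, fix a compact open subgroup. Since $I(y^*)$ is irreducible, some fixed linear combinations of translates of $\phi_y$ form a basis of its fixed vectors at $y^*$, and hence for generic $y$. The coordinates of any other fixed combination in this basis are rational in $y$ and regular at $y^*$. The resulting identities for $\cW_y$ hold for small $y$, and therefore at $y^*$.

Thus $\cW_{y^*}$ comes from an $(N,\psi_\varphi)$-equivariant functional on $I(y^*)$. Its value at the reference lattice is $1$. By uniqueness, it equals $\cW$.
\end{proof}

\subsection{Reduction to a lattice count}
A \emph{stable lattice} in $\cM$ is a family of lattices $\Lambda_{i,l}\subset\cM_{i,l}$ that is preserved by all arrows and contains $e$. Put $[\Lambda_i]:=\sum_l[\Lambda_{i,l}]$.

\begin{prop}\label{prop:lat}
For normalized unramified data, $Z_v=\sum_{\Lambda\text{ stable}}\prod_iz_i^{[\Lambda_i]}$.
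\end{prop}
\begin{proof}
\emph{Step 1.} By the Iwasawa decomposition, \eqref{=Zv} is a sum over the graded lattices $\Lambda\subset V$ that contain $e$. Put $\Lambda_W:=\Lambda\otimes\cO^p$. Suppose that $\cW(x\Lambda_W)\ne0$ for some $x\in X$. Then $\psi_\varphi$ is trivial on the stabilizer of $x\Lambda_W$ in $N$. By duality, some $\zeta\in x^{-1}(\varphi+\fh_{\le0})x$ preserves $\Lambda_W$. By Lemma \ref{lem:poly}, applied in a basis of $\Lambda$, so does $x$. Hence
\begin{equation}\label{=sum}
Z_v=\sum_\Lambda\big(\chi_v(\varpi)q^{-s}\big)^{[\Lambda]}\ \frac{\vol\big(X\cap\GL(\Lambda_W)\big)}{\vol\big(N_V\cap\GL(\Lambda)\big)}\ \prod_j\cW_j(\Lambda_{W_j}).
\end{equation}

\emph{Step 2.} Denote the chains in \eqref{=sph} by $(\tilde\Lambda_a)$, with $\tilde\Lambda_0=\Lambda_W$. We claim that $\Lambda$, together with one chain for each $j$, amounts to a stable lattice in $\cM=\cM(\cA)$. The correspondence is
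$$\Lambda_a:=\tilde\Lambda_a\ \ (a\ge p),\qquad\Lambda_a:=f^{p-a}\tilde\Lambda_a\ \ (a\le p).$$
For $a\le p$ we have $\varphi^aW=f^aW+\varphi^pW$ and $f^aW=\ker f^{p-a}$. A chain satisfies $f^a\Lambda_W\subset\tilde\Lambda_a\subset\Lambda_W$. Thus
\begin{equation}\label{=tilde}
\tilde\Lambda_a=\{x\in\Lambda_W:\ f^{p-a}x\in\Lambda_a\},\qquad[\tilde\Lambda_a]=[\Lambda_a]+(p-a)[\Lambda]\qquad(a\le p).
\end{equation}
A chain also satisfies $b\Lambda\subset\Lambda_p$ and $c\Lambda_p\subset\Lambda$. Conversely, in a stable lattice $\Lambda_p$ is preserved by $f$ and $c\Lambda_p\subset\Lambda$, so that $\Lambda_p\subset\Lambda_W$. Then $\Lambda_a\subset f^{p-a}\Lambda_W$ for $a\le p$, and \eqref{=tilde} defines a lattice with image $\Lambda_a$. In both directions we have $b\Lambda\subset\Lambda_p$ and $\varphi=f+bc$. Therefore the conditions $\varphi\tilde\Lambda_a\subset\tilde\Lambda_{a+1}\subset\tilde\Lambda_a$ for all $a<p$ are equivalent to $f\tilde\Lambda_a\subset\tilde\Lambda_{a+1}\subset\tilde\Lambda_a$. These are in turn equivalent to $f\Lambda_{a+1}\subset\Lambda_a\subset\Lambda_{a+1}$. This proves the claim.

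Since $\lambda_1^p\prod_{a<p}z_a^{p-a}=\lambda_1\cdots\lambda_p$, a stable lattice contributes $q^{\sum_dE_d[\Lambda^d]}\prod_iz_i^{[\Lambda_i]}$ to \eqref{=sum}. Here, with $v_d:=\dim V^d$,
$$E_d:=v_{<d}-v_{>d}+\sum_j\Big(\sum_{r=1}^{p-1}(p-r)(v_{\le d-r}-v_{\ge d+r})+\frac{pm(n-1)}2-\sum_{a=0}^{p-1}\dim(\varphi W)^{\le d+a}\Big).$$
The first two terms come from $N_V$, the sum over $r$ from $X$, and the rest from \eqref{=sph}.

\emph{Step 3.} It remains to show that $E_d=0$ for $0\le d<h/2$, that is, in all degrees of $V$. For $d\ll0$, equation \eqref{=dim} gives
$$E_d=-w+\sum_j\frac{p(w-m)}2=-1 .$$
Put $[k]:=1+u+\dots+u^{k-1}$, and let $V(u)$ be the Hilbert series of $V$. Since $W$ is a free graded module over $K_v[\varphi]/(\varphi^n)$, the Hilbert series of $\varphi^aW$ is $u^a[n-a][p]V(u)/[n]$. We have the identities
$$\sum_{r=1}^{p-1}(p-r)(u^r+u^{1-r})=u^{2-p}[p][p-1],\qquad[p][n-1]-[p-1][n]=u^{p-1}[n-p].$$
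They give
\begin{align*}
\sum_d(E_d-E_{d-1})u^d&=V(u)\Big(1+u+\sum_ju^{2-p}[p]\Big([p-1]-\frac{[p][n-1]}{[n]}\Big)\Big)\\
&=V(u)\Big(1+u-\sum_j\frac{u[p][n-p]}{[n]}\Big).
\end{align*}
The coefficient of $u^d$ in the last expression is $\dim\cM_{\beta,2d}+\dim\cM_{\beta,2d-2}-\dim Y_{\beta,2d-1}$. By \eqref{=Hilb}, the expression equals $1+u^{h/2}$. Hence $E_d=0$ for $0\le d<h/2$.
\end{proof}

\subsection{Counting stable lattices}
By \eqref{=Lroots} and Proposition \ref{prop:lat}, the next proposition completes the proof of Theorem \ref{thm:main}\eqref{it:unr}. When all $\cM_{i,l}$ have dimension at most one, it is a generating function for reverse plane partitions, and the reflections below reduce to toggles, cf.\ \cite{GPT}. Similar products over roots occur as vertex functions of quiver varieties, see \cite{DJ}.

\begin{prop}
As formal power series in the $z_i$,
$$\sum_{\Lambda\text{ stable}}\ \prod_iz_i^{[\Lambda_i]}=\prod_{\gamma>0}\ \prod_{k=0}^{\gamma_\beta-1}(1-q^kz^\gamma)^{-1}.$$
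\end{prop}
\begin{proof}
Let $Z_D$ be the analogous sum for the quotient of $\cM$ by the paths of length greater than $D$. Thus $Z_{-1}=1$, and we want $Z_{h-2}$. Write $i\equiv D$ if the distance from $\beta$ to $i$ has the parity of $D$. Let $s_D$ be the product of the commuting simple reflections at the vertices $i\equiv D$. It acts on monomials by $z^\gamma\mapsto z^{s_D\gamma}$. We claim that
\begin{equation}\label{=rec}
Z_D=s_D(Z_{D-1})\prod_{i\equiv D}\ \prod_{k=0}^{\dim\cM_{i,D}-1}(1-q^kz_i)^{-1}\qquad(0\le D\le h-2).
\end{equation}

Fix the lattices at all vertices $i'\not\equiv D$, and let $i\equiv D$. For $l\le D$, let $A_l\subset\cM_{i,l}$ be the image of the lattice in $Y_{i,l-1}$, with $A_0:=\cO e$ if $i=\beta$. For $l\le D-2$, let $B_l\subset\cM_{i,l}$ be the preimage of the lattice in $Y_{i,l+1}$. The conditions on the lattices at $i$ are $A_l\subset\Lambda_{i,l}\subset B_l$ for $l\le D-2$, and $A_D\subset\Lambda_{i,D}$. The former are exactly the conditions that occur in $Z_{D-1}$. The sum over $\Lambda_{i,D}$ is the zeta function of a free $\cO$-module, and equals
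$$z_i^{[A_D]}\prod_{k=0}^{\dim\cM_{i,D}-1}(1-q^kz_i)^{-1}.$$
A finite $\cO$-module is isomorphic to its dual, so it has as many submodules of a given length as of that colength. Hence for $l\le D-2$ we may replace $[\Lambda_{i,l}]$ by $[A_l]+[B_l]-[\Lambda_{i,l}]$ in the sum. By \eqref{=mesh} we have $[B_{l-2}]+[A_l]=\sum_{i'\sim i}[\Lambda_{i',l-1}]$. So the exponent of $z_i$ becomes
$$\sum_{i'\sim i}[\Lambda_{i'}]-\sum_{l\le D-2}[\Lambda_{i,l}] .$$
This is the action of the reflection at $i$, and \eqref{=rec} follows.

Thus $Z_{h-2}$ is the product of the factors $(1-q^kz^{\gamma(i,D)})^{-1}$, where $\gamma(i,D):=s_{h-2}\cdots s_{D+1}\alpha_i$, $i\equiv D$ and $0\le k<\dim\cM_{i,D}$. To identify these roots, put
$$\mu_D:=\omega_\beta-\sum_{i,\ l\le D}(\dim\cM_{i,l})\alpha_i .$$
By \eqref{=Hilb}, $(\mu_{D-1},\alpha_i)=\dim\cM_{i,D}$ for $i\equiv D$. Hence $\mu_D=s_D\mu_{D-1}$. Since $\mu_{h-2}=-\omega_\beta$, we get
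$$\dim\cM_{i,D}=-(\mu_D,\alpha_i)=(\omega_\beta,\gamma(i,D))=\gamma(i,D)_\beta .$$
Conversely, let $\gamma$ be a root with $\gamma_\beta>0$, and put $\gamma^{(D)}:=s_{D+1}\cdots s_{h-2}\gamma$. Then $(\mu_D,\gamma^{(D)})<0$ for all $D$. In particular $\gamma^{(-1)}$ is negative, while $\gamma^{(h-2)}=\gamma$ is positive. The roots $\gamma^{(D)}$ and $\gamma^{(D-1)}$ have opposite signs exactly when $\gamma^{(D)}=\pm\alpha_i$ with $i\equiv D$. The inequality excludes the minus sign. So the sign changes exactly once, and $\gamma=\gamma(i,D)$ for exactly one pair $(i,D)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(\ref{it:ram}), Theorem \ref{thm:cube} and Corollary \ref{cor:pole}}\label{sec:ram}

\subsection{Non-vanishing of the local integrals}
Fix any place $v$ and work over $K_v$. Lemma \ref{lem:est} holds for $\cW_v$, with the same proof. For $m\in M$, the columns of $m^{-1}$ are words in $m^{-1}tm$ applied to $m^{-1}e$. So after integration over $X$, the integrand of \eqref{=Zv} is bounded on $M$ by $\|m\|^{r'}(1+|m^{-1}|)^{-B}|\det m|^{-\re s}$, for every $B$. Hence \eqref{=Zv} converges absolutely and is holomorphic in a right half-plane. The same bound applies to the partial integrals below, locally uniformly in $\xi_v$.

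\begin{lemma}\label{lem:nonvan}
For every $s$ with $\re s\gg0$ there are $\xi_v$ and $\Phi_v$ with $Z_v(\xi_v,\Phi_v,s)\ne0$. If $v$ is finite, they can be chosen so that $Z_v$ is a non-zero constant.
\end{lemma}
\begin{proof}
Let $\sigma_k$, $0\le k\le k_0$, be the successive truncations of $\sigma$. Let $N_k$ and $\varphi_k$ be the attached groups and matrices, and let $\fx_k,\fy_k$ be as in Lemma \ref{lem:step}, with $R=V^{>k}$. Let $P_k\subset G$ consist of the elements that preserve $V^{\le d}$ and act trivially on $V^{\le d}/V^{<d}$ for all $d\le k$. It normalizes $N_k$ and fixes $\psi_{\varphi_k}$. The groups $Q_k:=(U\cap N_k)\rtimes P_k$ decrease from $Q_0=U\rtimes P$, and \eqref{=Zv} is an integral over $Q_{k_0}\backslash(U\rtimes G)$. We integrate in stages. Put $\ell_{k_0}:=\cW_v$ and
\begin{equation}\label{=ell}
\ell_k(\xi):=\int_{P_{k+1}\backslash P_k}\int_{\fx_k}\ell_{k+1}\big((1+x)g\,\xi\big)\,\nu_{s+c_k}(g)\,dx\,dg ,
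\end{equation}
where the real constants $c_k$ account for the modulus characters. Then
$$Z_v=\int_{P\backslash G}\ell_0(g\xi)\,\Phi_v(g^{-1}e)\,\nu_s(g)\,dg .$$
By downward induction, $\ell_k$ is $(N_k,\psi_{\varphi_k})$-equivariant. Indeed, $N_k=(N_k\cap N_{k+1})\rtimes(1+\fx_k)$, and the two characters agree on the intersection.

Let $\phi$ be a Schwartz function on $\fy_k$, and replace $\xi$ by $\int\phi(y)(1+y)\xi\,dy$. We may take $g\in\GL(R)$ in \eqref{=ell}. By the equivariance of $\ell_{k+1}$, the integrand is multiplied by
$$\hat\phi\big(g^{-1}\eta+[\varphi_k,g^{-1}x]\big),\qquad\eta:=\varphi_{k+1}-\varphi_k .$$
We saw in Lemma \ref{lem:step} that $\fy_k^*$ is the direct sum of the space of reduced elements and of $[\varphi_k,\fx_k]\cong\fx_k$. The images of the components of $\eta$ span $V^{k+1}$, so $g^{-1}\eta$ determines the coset of $g$. Hence the argument of $\hat\phi$ embeds $Q_{k+1}\backslash Q_k$ in $\fy_k^*$ as a locally closed submanifold.

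Suppose that $\ell_{k+1}(\xi)\ne0$. Take $\hat\phi\ge0$ supported close to $\eta$, with $\hat\phi(\eta)>0$. Then $\ell_k$ does not vanish on the new vector. If $v$ is finite and the support is small enough, its value is $\ell_{k+1}(\xi)$ times a positive constant independent of $s$. We proceed down to $k=0$, and finally take $\Phi_v$ supported close to $e$.
\end{proof}

This proves Theorem \ref{thm:main}\eqref{it:ram} for finite $v$. For Archimedean $v$ it follows from Lemma \ref{lem:nonvan} and repeated use of the next lemma, which is of Bernstein--Sato type.

\begin{lemma}
Let $v$ be Archimedean. For all $\xi_v$ and $\Phi_v$, the function $Z_v(\xi_v,\Phi_v,s+2/[K_v:\mathbb R])$ is a finite sum of local integrals $Z_v(\xi'_v,\Phi'_v,s)$.
\end{lemma}
\begin{proof}
If $y(\zeta)$ is invertible, then $y(\zeta)^{-1}\zeta\,y(\zeta)=\varphi_{t(\zeta)}$ for a tuple $t(\zeta)$. Each $t_{j,r}(\zeta)$ is homogeneous of degree $r$ in $\zeta$. Let $b_1,\dots,b_w$ be our basis of monomials of $\cA$. For $\zeta\in\fh$ and $u\in V$ put
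$$D(\zeta,u):=\det y(\zeta)^{c}\cdot\det\big(b_1(t(\zeta))u,\dots,b_w(t(\zeta))u\big),$$
where $c$ is so large that $D$ is a polynomial. It is homogeneous in $\zeta$, and $D(\varphi,e)=1$. By \eqref{=y}, it is $U$-invariant and satisfies $D(g\zeta g^{-1},gu)=\det g\cdot D(\zeta,u)$ for $g\in G$. The first identity in \eqref{=y} also holds for the torus that scales $\eps_a$ by the $a$-th power. Hence $D(\cdot,e)$ is an eigenvector of the torus that defines the grading of $\fh$.

Regard $\fh$ as a real Lie algebra. Identify $Y\in\fh$ with the linear function $\zeta\mapsto d\psi_v(\tr Y\zeta)$. Let $\mathcal D(u)$ be the symmetrization of $D\bar D(\cdot,u)$ in the complexified enveloping algebra, and let $\delta$ be its order. The grading torus scales $\varphi$, and $D(\varphi,e)\ne0$. So $\mathcal D(e)$ has degree $-\delta$ in the grading.

Write $\mathcal D(e)$ in a Poincar\'e--Birkhoff--Witt basis in which degrees increase from left to right. A monomial of length at most $\delta$ and degree $-\delta$ either begins with an element of $\fh_{\le-2}$, or is a product of $\delta$ elements of $\fh_{-1}$. The functional $\cW_v$ kills monomials of the first kind, and evaluates those of the second kind at $\varphi$. Therefore $\cW_v\circ\mathcal D(e)=\cW_v$. By the equivariance of $D$, for $x\in X$ and $g\in G$ we get
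$$\cW_v\big(xg\,\mathcal D(g^{-1}e)\xi_v\big)=\big(\det g\cdot\overline{\det g}\big)^{-1}\cW_v(xg\,\xi_v).$$
It remains to expand $\mathcal D(u)$ in monomials in the real coordinates of $u$, and to absorb these monomials in $\Phi_v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cube} and Corollary \ref{cor:pole}}\label{subsec:PfCor}
For $\wedge^37$ we have $w=7$ and $m=3$. These are coprime, so we can take $\bT=1$. The positive pieces of the grading of $E_7$ are $\wedge^3$ and $\wedge^6$. For $\wedge^38$ we have $w=16$ and $m=6$, and the positive pieces of the grading of $E_8$ are $\wedge^3$, $\wedge^6$ and $\mathrm{std}\otimes\det$. Thus Theorem \ref{thm:cube} is a special case of Theorem \ref{thm:main}.

Now let $n=7$, so that $\omega=\omega_\pi^{-3}$, and let $s_0\in\C$. By Theorem \ref{thm:main}, a finite sum of integrals $\int F_\xi\cdot E$ equals $\cL^S(s)$ times a function that is holomorphic in a right half-plane containing $s_0$ and non-zero at $s_0$. Hence $\cL^S$ is meromorphic on $\C$, and its poles are simple and lie among those of $E$. If it has a pole at $s=1$, then some $F_\xi$ pairs non-trivially with the residue of $E$, which is a multiple of $\chi(\det g)^{-1}$.

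Finally, $L^S(2s,\pi,\wedge^6\otimes\chi^2)$ and $L^S(2s-1,\pi,\wedge^6\otimes\chi^2)$ are standard $L$-functions of a twist of $\pi^\vee$. They do not vanish for $\re s\ge1$ by \cite{JS76,JS81}. Dividing $\cL^S$ by them gives Corollary \ref{cor:pole}. \hfill$\Box$

\begin{thebibliography}{CFGK19}

\bibitem[CFGK19]{CFGK19} Y. Cai, S. Friedberg, D. Ginzburg, E. Kaplan, \emph{Doubling constructions and tensor product $L$-functions: the linear case}, Invent. Math. \textbf{217} (2019).

\bibitem[CFGK]{CFGK} Y. Cai, S. Friedberg, D. Gourevitch, E. Kaplan, \emph{The generalized doubling method: $(k,c)$ models}, arXiv:2109.11309.

\bibitem[DJ]{DJ} H. Dinkins, J. Jang, \emph{Vertex functions of type $D$ Nakajima quiver varieties}, arXiv:2502.13937.

\bibitem[FG]{FG} S. Friedberg, D. Ginzburg, \emph{Dimensions of automorphic representations, $L$-functions and liftings}, arXiv:1904.07759.

\bibitem[GPT]{GPT} A. Garver, R. Patrias, H. Thomas, \emph{Minuscule reverse plane partitions via quiver representations}, Selecta Math. \textbf{29} (2023).

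\bibitem[Gi06]{Gi06} D. Ginzburg, \emph{Certain conjectures relating unipotent orbits to automorphic representations}, Israel J. Math. \textbf{151} (2006).

\bibitem[Gi15]{Gi15} D. Ginzburg, \emph{Classification of some global integrals related to groups of type $A_n$}, arXiv:1504.01875.

\bibitem[GH]{GH} D. Ginzburg, J. Hundley, \emph{A new tower of Rankin--Selberg integrals}, arXiv:math/0512093.

\bibitem[GR]{GR} D. Ginzburg, S. Rallis, \emph{The exterior cube $L$-function for $\GL(6)$}, Compositio Math. \textbf{123} (2000).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis, D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GGS17]{GGS17} R. Gomez, D. Gourevitch, S. Sahi, \emph{Generalized and degenerate Whittaker models}, Compositio Math. \textbf{153} (2017).

\bibitem[GGS21]{GGS21} R. Gomez, D. Gourevitch, S. Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier \textbf{71} (2021).

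\bibitem[Ich]{Ich} A. Ichino, \emph{On the regularized Siegel--Weil formula}, J. Reine Angew. Math. \textbf{539} (2001).

\bibitem[JS76]{JS76} H. Jacquet, J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. \textbf{38} (1976).

\bibitem[JS81]{JS81} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981).

\bibitem[JS90]{JS90} H. Jacquet, J. Shalika, \emph{Exterior square $L$-functions}, in: Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

\bibitem[JL]{JL} D. Jiang, B. Liu, \emph{On Fourier coefficients of automorphic forms of $\GL(n)$}, Int. Math. Res. Not. (2013).

\bibitem[Kim]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[KS]{KS} H. Kim, F. Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. of Math. \textbf{155} (2002).

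\bibitem[La]{La} R. P. Langlands, \emph{Euler products}, Yale University Press, 1971.

\bibitem[Ma]{Ma} A. Maffei, \emph{Quiver varieties of type $A$}, Comment. Math. Helv. \textbf{80} (2005).

\bibitem[MOV]{MOV} A. Malkin, V. Ostrik, M. Vybornov, \emph{Quiver varieties and Lusztig's algebra}, Adv. Math. \textbf{203} (2006), arXiv:math/0403222.

\bibitem[MV]{MV} I. Mirkovi\'c, M. Vybornov, \emph{On quiver varieties and affine Grassmannians of type $A$}, C. R. Math. Acad. Sci. Paris \textbf{336} (2003).

\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. \textbf{152} (2000).

\bibitem[Sh]{Sh} F. Shahidi, \emph{On the Ramanujan conjecture and finiteness of poles for certain $L$-functions}, Ann. of Math. \textbf{127} (1988).

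\bibitem[Shi]{Shi} T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $P$-adic fields}, Proc. Japan Acad. \textbf{52} (1976).

\end{thebibliography}

\end{document}
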